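\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Man}{\mathrm{Man}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Local deformations of torsion packets]{Local deformations of torsion packets: Schiffer variations and a linear Manin--Mumford bound}
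\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Torsion packets, movements of branch points, Manin map, jet spaces, uniform Mordell--Lang.}
\subjclass[2020]{14H40, 11G30, 14G05, 12H05, 32G20}

\begin{abstract}
We prove that a torsion packet on a non-isotrivial curve of genus $g\geq 2$ in characteristic zero has at most $36g$ points. The order of growth is optimal; the best previous bound was quadratic. More generally such a curve has at most $36(g+r)4^{r/(g-1)}$ points in a subgroup of rank $r$ of its Jacobian. We deduce that a linear bound on torsion packets holds for all complex curves, with at most finitely many exceptions in each genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the number of torsion points on a smooth projective curve $C$ of genus $g\geq 2$. Two points of $C$ are in the same \emph{torsion packet} if their difference has finite order in the Jacobian $\Jac(C)$. Equivalently, a torsion packet is the preimage of the torsion subgroup under an Abel--Jacobi embedding
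$$\iota:C\to \Jac(C).$$
We refer to \cite{BP01} for examples and basic properties. By Raynaud's solution of the Manin--Mumford conjecture (see \cite{RA83}), torsion packets on complex curves are finite. They can have at least $2g+2$ points, as the Weierstrass points of a hyperelliptic curve show.

Mazur asked in \cite{MA86} whether their size is bounded in terms of $g$, and more generally whether the number of points of $\iota(C)$ in a subgroup $\Gamma$ of finite rank $r=\dim \Gamma\otimes\mathbb Q$ is bounded in terms of $g$ and $r$. For curves which cannot be defined over $\Qbar$ this was answered by Buium (see \cite{BU92,BU94}), who combined Manin's differential equations \cite{MA63} with jet spaces. His method was developed by Hrushovski--Pillay and Binyamini (see \cite{HP00,BI17}), and gives bounds which grow at least exponentially with $g$. The general case follows from the work of Dimitrov--Gao--Habegger \cite{DGH21} and K\"uhne \cite{KU21}.

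What remains open is the true size of these bounds. For a non-isotrivial curve over a function field of any characteristic, Looper--Silberman--Wilms proved in \cite{LSW21} that a torsion packet has at most
$$16g^2+32g+124$$
points. To our knowledge no bound of smaller order has been obtained, so that even in this geometric case the order of growth was only known to lie between $g$ and $g^2$. Our first result determines it in characteristic zero (see Corollary \ref{cor_families} and Theorem \ref{thm_exceptions} below).

\begin{theorem}\label{thm_intro1}
Let $g\geq 2$.
\begin{enumerate}
\item If a complex curve of genus $g$ cannot be defined over $\Qbar$, then each of its torsion packets has at most $36g$ points.
\item If $g\geq 4$, then up to isomorphism only finitely many complex curves of genus $g$ have a torsion packet with more than $1008g$ points.
\end{enumerate}
\end{theorem}

Since every finitely generated field of characteristic zero embeds in $\C$, part (1) covers all non-isotrivial curves over function fields of characteristic zero. Hyperelliptic curves show that both parts are optimal up to the constants. We do not control the finitely many exceptions in part (2).

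For subgroups of positive rank, the strongest explicit results we know of are those of Yu \cite{YU23} over function fields and of Yu--Yuan--Zhou \cite{YYZ26} in general. The latter have the form $c_1c_2^r$, with $c_1$ polynomial in $g$ and $c_2=1+O(\log g/g)$. Like \cite{LSW21}, they rest on height inequalities. In the geometric case we obtain the following (see Theorem \ref{thm_main} and Corollary \ref{cor_families} below for more precise statements).

\begin{theorem}\label{thm_intro2}
Let $C$ be a complex curve of genus $g\geq 2$ which cannot be defined over $\Qbar$, let $\iota$ be an Abel--Jacobi embedding, and let $\Gamma\subseteq\Jac(C)$ be a subgroup of finite rank $r$. Then
$$|\iota(C)\cap\Gamma|\leq 36\,(g+r)\,4^{\lfloor r/(g-1)\rfloor}.$$
\end{theorem}

The base of the exponential is thus $1+O(1/g)$. When $r/g$ is bounded the estimate is linear in $g+r$, which is again the optimal order (see Example \ref{ex_hyperelliptic}). As further applications, a non-isotrivial family over a fixed base has $O(g)$ sections, and there are at most $10gg'4^{g'}$ non-constant maps from a curve of genus $g'$ to a curve of genus $g$.

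The proofs take their lead from the work of Francaviglia--Ruffoni \cite{FR19} on branched projective structures. There a deformation which preserves the holonomy is realized as a movement of branch points, i.e.\ as a Schiffer variation. Its effect is computed from the poles of a vector field at those points, and the Riemann--Roch theorem converts the local computation into a restriction on the branching divisor. An abelian integral is the developing map of a branched projective structure whose holonomy is given by its periods, and integrals between points of a torsion packet are rational combinations of periods. So if the periods are preserved, the points of the packet stay at rest while the branch points move. We show that a deformation of this kind can keep only $O(g+r)$ points at rest. The reason is that the number of poles it creates and the number of linear conditions it imposes are governed by the same divisor, and Clifford's theorem compares the two. In general no differential has constant periods, and we reduce to a bounded number of multivalued movements by an intersection argument on a jet space of order about $3+2r/g$.

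The differential equations we use are Manin's, and the idea of intersecting them in a jet space is Buium's. Counting zeros of integrals which vanish on $\Gamma$ is the principle of the Chabauty--Coleman method \cite{CO85}, where Clifford's theorem was used by Stoll \cite{ST06}. For a different use of Schiffer variations in the study of sections of Jacobian fibrations see \cite{FP26}.

The plan of the paper is the following. Section \ref{sec_preliminaries} recalls jets and Manin's construction, and presents the motivating example. In Section \ref{sec_local} we study movements of branch points, carry out the intersection argument, and prove Theorem \ref{thm_intro2}, which contains part (1) of Theorem \ref{thm_intro1}. In Section \ref{sec_algebraic} we prove part (2), using the relative Manin--Mumford theorem of Gao--Habegger.

\section{Preliminaries}\label{sec_preliminaries}

In this section and the next one $K$ is an algebraic closure of $\C(t)$, with the derivation $\partial=d/dt$. We let $C$ be a smooth connected projective curve of genus $g\geq 2$ over $K$, with function field $F$ and canonical bundle $\Omega$, and we fix a basis $\eta_1,\dots,\eta_g$ of $H^0(C,\Omega)$. Any finite amount of data on $C$ is defined over a finite extension of $\C(t)$. It therefore gives a holomorphic family of Riemann surfaces $C_t$ over a small disk, in which points of $C(K)$ become holomorphic sections.

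\subsection{Jets of points}
For $z\in F\setminus K$ let $\partial_z$ be the $K$-linear derivation of $F$ with $\partial_zz=1$, and let $\partial_t$ be the extension of $\partial$ with $\partial_tz=0$. They commute. We call $z$ a coordinate on an affine open set $U$ if $z$ is regular and $dz$ has no zeros on $U$. In this case let
$$R(U)=\mathcal O(U)[z_1,z_2,\dots],$$
with the derivation $D$ given by $Df=\partial_tf+z_1\partial_zf$ for $f\in\mathcal O(U)$, and $Dz_j=z_{j+1}$.

If $A$ is a $K$-algebra with a derivation extending $\partial$, then every $K$-algebra homomorphism $\mathcal O(U)\to A$ extends uniquely to a homomorphism $R(U)\to A$ commuting with the derivations. Hence these rings do not depend on the coordinate, and glue to a sheaf $R$ on $C$, with generic stalk $R_F=F[z_1,z_2,\dots]$. A point $x\in C(K)$ defines an evaluation
$$f\mapsto f[x]\in K,\qquad z_j[x]=\partial^j(z(x)),\qquad (Df)[x]=\partial(f[x]).$$
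We give $z_j$ \emph{weight} $j$. If $z'$ is another coordinate, then
\begin{equation}\label{eq_change}
z'_j=\frac{dz'}{dz}\,z_j+(\text{a polynomial of weight at most $j$ in } z_1,\dots,z_{j-1}),
\end{equation}
so the filtration by weight is intrinsic. For $p\in C(K)$ the derivation $D$ extends continuously to $\widehat R_p=\widehat{\mathcal O}_p[z_1,z_2,\dots]$.

\begin{definition}\label{def_constant}
A point $x\in C(K)$ is \emph{constant} if $\partial$ extends to a derivation of the sheaf $\mathcal O_C$ which preserves the ideal of $x$.
\end{definition}

Such a derivation is a holomorphic vector field on the family which lifts $d/dt$ and is tangent to $x$. Integrating it we see that the isomorphism class of $(C_t,x(t))$ does not depend on $t$. In particular a non-isotrivial curve has no constant points.

\subsection{Manin functions}
The material in this section goes back to \cite{MA63}. We include proofs because we need it in a specific form.

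\begin{definition}\label{def_manin}
A \emph{Manin function} of order at most $w$ is a global section $\mu$ of $R$ for which there are $c_{ij}\in K$ ($1\leq i\leq g$, $0\leq j\leq w$) with the following property: for every $p\in C(K)$, if $\phi_i\in\widehat{\mathcal O}_p$ is a formal primitive of $\eta_i$, then the element
$$\mu-\sum_{i,j}c_{ij}D^j\phi_i$$
of $\widehat R_p$ belongs to $K$. These functions form a $K$-vector space $\Man_w$.
\end{definition}

An element of $\Man_0$ is a regular function on $C$, so $\Man_0=K$. For $w\geq1$ we call $\omega=\sum_ic_{iw}\eta_i$ the \emph{symbol} of $\mu\in\Man_w$. By the Leibniz rule we can write at each point
\begin{equation}\label{eq_local}
\mu=D^w\phi+\sum_{j<w}D^j\psi_j,\qquad \phi,\psi_j\in\widehat{\mathcal O}_p,\quad d\phi=\omega.
\end{equation}
Thus $\mu$ has weight at most $w$, and if $\omega=a\,dz$ then
\begin{equation}\label{eq_solve}
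\mu=a\,z_w+(\text{a polynomial in } z_1,\dots,z_{w-1}).
\end{equation}
In particular the symbol is a well-defined linear map on $\Man_w$, with kernel $\Man_{w-1}$. Moreover $D\mu$ belongs to $\Man_{w+1}$ and has the same symbol as $\mu$.

\begin{lemma}\label{lem_dimension}
$\dim_K\Man_w\geq (w-1)g+1$.
\end{lemma}
\begin{proof}
Fix $z\in F\setminus K$ and write $\eta_i=a_i\,dz$. Define $E_{ij}\in R_F$ by $E_{i0}=0$ and $E_{i,j+1}=DE_{ij}+z_1\partial_t^ja_i$. Over the completion of $F$ at any point we have, by induction,
\begin{equation}\label{eq_E}
D^j\phi_i=\partial_t^j\phi_i+E_{ij}.
\end{equation}
It follows that the Manin functions with coefficients $c_{ij}$ are exactly the elements
\begin{equation}\label{eq_explicit}
\mu=\sum c_{ij}E_{ij}+h,\qquad\text{with } h\in F,\quad dh=\sum c_{ij}\,\partial_t^ja_i\,dz.
\end{equation}
Indeed such a $\mu$ differs from $\sum c_{ij}D^j\phi_i$ by a Laurent series killed by $\partial_z$, i.e.\ by an element of $K$, and in particular it is regular everywhere. Conversely, for a Manin function $\mu$ the element $h=\mu-\sum c_{ij}E_{ij}$ of $R_F$ does not involve the $z_j$ and has the stated differential.

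The forms $\partial_t^ja_i\,dz=d(\partial_t^j\phi_i)$ have no residues, and rational forms without residues modulo exact ones form a space of dimension $2g$. So the pairs $((c_{ij}),h)$ as in \eqref{eq_explicit} form a space of dimension at least $(w+1)g-2g+1$. If $\mu=0$, looking at symbols gives $c_{ij}=0$ for $j\geq1$, and then $h=0$ and $c_{i0}=0$.
\end{proof}

Over a disk we can identify all the real tori $\Jac(C_t)=H_1(C_t,\mathbb R)/H_1(C_t,\mathbb Z)$. A section of the family of Jacobians is \emph{flat} if it is constant under this identification. Torsion sections are flat, and so are the sections given by complex points of a constant abelian subvariety.

\begin{lemma}\label{lem_abel}
If $\sum n_kx_k$ is a divisor of degree zero whose class is flat, then $\sum n_k\mu[x_k]=0$ for every Manin function $\mu$.
\end{lemma}
\begin{proof}
Work over a disk on which $\mu$ and all the other data are holomorphic, so that $\mu$ can be evaluated on any holomorphic section. Near a point of the total space choose holomorphic functions $\Phi_i$ whose differentials along the fibers are the $\eta_i$. By \eqref{eq_E} and \eqref{eq_explicit} the difference $\mu-\sum c_{ij}D^j\Phi_i$ depends only on $t$. So for nearby sections $x,y$ we have
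$$\mu[y]-\mu[x]=\sum c_{ij}\,\partial^j\int_{x(t)}^{y(t)}\eta_i.$$
By subdivision, if $\gamma_t$ is a continuous family of real $1$-chains with fixed coefficients and boundary $\sum n_kx_k(t)$, then $\sum n_k\mu[x_k]=\sum c_{ij}\,\partial^j\int_{\gamma_t}\eta_i$. Flatness means that, after adding to $\gamma_t$ a fixed real cycle, all these integrals vanish identically.
\end{proof}

\subsection{Equations for a set of small rank}
Let $P\subset C(K)$ be a finite non-empty set.

\begin{definition}
We say that $P$ has \emph{differential rank at most $r$} if the linear forms $\mu\mapsto\mu[x]$ on $\bigcup_w\Man_w$, for $x\in P$, span a $K$-vector space of dimension at most $r+1$. We set
$$W_w=\{\mu\in\Man_w \ | \ \mu[x]=0\text{ for all }x\in P\},$$
and for $w\geq1$ we denote by $V_w\subseteq H^0(C,\Omega)$ the space of symbols of elements of $W_w$.
\end{definition}

By Lemma \ref{lem_abel}, if the differences of points of $P$ generate a group of rank at most $r$ modulo flat sections, then $P$ has differential rank at most $r$. Notice that $W_0=0$, and that $DW_w\subseteq W_{w+1}$, so that $V_1\subseteq V_2\subseteq\cdots$. For a set of differential rank at most $r$, Lemma \ref{lem_dimension} gives
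\begin{equation}\label{eq_count}
\dim V_1+\dots+\dim V_w=\dim W_w\geq (w-1)g-r.
\end{equation}

\begin{example}\label{ex_isoperiodic}
Suppose that $\omega\neq0$ has periods independent of $t$, and that $P$ lies in a torsion packet. Let $\Phi=\int_{x}\omega$ be the multivalued primitive based at a point $x\in P$. It is the developing map of a branched translation structure on $C_t$ with constant holonomy. Its values on $P$ are rational combinations of periods, hence constant. So $D\Phi$ is single-valued, and is an element of $W_1$ with symbol $\omega$.

The equation $D\Phi=0$ defines a meromorphic lift of $d/dt$. Near a zero of $\omega$ of order $\ell$ we can write $\Phi=u^{\ell+1}+c(t)$, and the lift is
$$\frac{\partial}{\partial t}-\frac{c'(t)}{(\ell+1)u^{\ell}}\frac{\partial}{\partial u}.$$
This is the movement of a branch point considered in \cite[\S 3]{FR19}, whose Beltrami differential is, to first order and up to sign, the $\overline\partial$-derivative of a cut-off of the second term. Away from the zeros of $\omega$ the points of $P$ are trajectories of this vector field.
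\end{example}

\section{The local structure of a set of small rank}\label{sec_local}

Throughout this section $P\subset C(K)$ is a finite non-empty set of non-constant points, of differential rank at most $r$. We first bound the number of points of $P$ which follow one vector field as in Example \ref{ex_isoperiodic}. Then we show that a few such fields account for all of $P$, up to a controlled number of points.

\subsection{Movements of branch points}
We need to allow the vector field to be multivalued.

\begin{definition}\label{def_movement}
A \emph{movement} of degree $e$ is a finite morphism $\pi:Z\to C$ of degree $e$ from a smooth connected projective curve, together with a derivation of $K(Z)$ extending $\partial$. It induces a homomorphism $R_F\to K(Z)$, which we call restriction to $Z$, and we denote the derivation by $D$ as well.

The movement is \emph{special} if some Manin function not in $K$ restricts to zero. It \emph{carries} $x\in C(K)$ if there is $q\in\pi^{-1}(x)$ at which every $z_j$ is regular with value $z_j[x]$, where $z$ is a coordinate at $x$.
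\end{definition}

We say that $q\in Z(K)$ is a \emph{branch point} of the movement if some $z_j$ has a pole at $q$, where $z$ is a coordinate at $\pi(q)$. In this case let $j_q\geq1$ be the first such index, $b_q$ the order of that pole, and $e_q$ the ramification index of $\pi$ at $q$. By \eqref{eq_change} these numbers do not depend on $z$. The derivation $D$ preserves all but finitely many local rings of $Z$, so there are finitely many branch points. The \emph{branching divisor} is the effective divisor on $C$ given by
$$B=\sum_p B(p)\,p,\qquad B(p)=\max_q\,\lceil b_q/e_q\rceil,$$
where $q$ runs over the branch points above $p$, and $B(p)=0$ if there are none.

\begin{lemma}\label{lem_nobranch}
A movement with $B=0$ carries only constant points.
\end{lemma}
\begin{proof}
Since $z_1$ has no poles, $D_0=\frac1e\mathrm{Tr}_{K(Z)/F}\circ D$ is a derivation of $F$ which extends $\partial$ and preserves every local ring of $C$. The difference $D|_F-D_0$ is a regular section of $\pi^*\Omega^{-1}$, which has negative degree, so $D|_F=D_0$. If $x$ is carried and $z$ is a coordinate vanishing at $x$, then $(D_0z)(x)=z_1[x]=0$. Hence $D_0$ preserves the ideal of $x$.
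\end{proof}

The next lemma is the local computation at a branch point.

\begin{lemma}\label{lem_poles}
Let $\mu\in\Man_w$, $w\geq1$, have symbol $\omega$.
\begin{enumerate}
\item The restriction of $\mu$ to $Z$ has poles bounded by $(2w-1)\pi^*B$.
\item If this restriction is zero, then $\omega\in H^0(C,\Omega(-B))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Poles occur only at branch points. Let $q$ be one of them, $p=\pi(q)$, and let $u$ be a uniformizer at $q$. On $K((u))$ the derivation $D$ is the sum of $(Du)\,\partial/\partial u$ and of $\partial$ acting on the coefficients. It does not preserve $K[[u]]$, so $Du$ has a pole, of order $\ell\geq1$ say. Therefore $D$ sends a regular series to one with a pole of order at most $\ell$, and it sends a pole of order $n>0$ to a pole of order exactly $n+\ell+1$. In particular $b_q\leq\ell$.

Choose $z$ vanishing at $p$. Then $\partial z/\partial u$ has order $e_q-1$. So $b_q=\ell+1-e_q$ if $j_q=1$, while $\ell+1\leq e_q$ if $j_q>1$. In both cases
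\begin{equation}\label{eq_ell}
b_q\leq e_qB(p),\qquad \ell+1\leq e_q+b_q\leq 2e_qB(p).
\end{equation}
Let $\psi\in\widehat{\mathcal O}_p$. Then $D^j\psi$ is regular at $q$ for $j<j_q$, and $D^{j_q}\psi-z_{j_q}\partial_z\psi$ is regular too. Hence for $j\geq j_q$ the order of the pole of $D^j\psi$ is at most
\begin{equation}\label{eq_polebound}
b_q+(j-j_q)(\ell+1).
\end{equation}
By \eqref{eq_local} and \eqref{eq_ell}, the pole of $\mu$ has order at most $b_q+(w-1)(\ell+1)\leq(2w-1)e_qB(p)$. This proves (1).

For (2) we may replace $\mu$ by a derivative, and assume $w\geq j_q$. Suppose that $e_q\ord_p\omega<b_q$. Then the term $D^w\phi$ in \eqref{eq_local} has a pole of order exactly
$$b_q-e_q\ord_p\omega+(w-j_q)(\ell+1)>(w-j_q)(\ell+1).$$
By \eqref{eq_polebound} and $b_q\leq\ell$, the other terms have poles of order at most $(w-j_q)(\ell+1)$. So $\mu$ has a pole at $q$, which is absurd. Hence $\ord_p\omega\geq\lceil b_q/e_q\rceil$ for every branch point $q$.
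\end{proof}

A large branching divisor produces many poles by (1), but by (2) it allows us to use Manin functions of low order. The two effects cancel.

\begin{proposition}\label{prop_movement}
A special movement of degree $e$ carries at most $e(6g+4r)$ points of $P$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem_nobranch} we may assume $B\neq0$. Let $s=g-h^0(C,\Omega(-B))$. Since the movement is special, Lemma \ref{lem_poles}(2) shows that $\Omega(-B)$ has a non-zero section. So $s<g$, and Clifford's theorem gives
$$0<\deg B\leq 2s.$$
Filtering by the order and using Lemma \ref{lem_poles}(2) again, we see that the elements of $\Man_w$ which restrict to zero form a space of dimension at most $w(g-s)$. Take $w=\lfloor (g+r)/s\rfloor+1$. Then \eqref{eq_count} gives
$$\dim W_w\geq wg-(g+r)>w(g-s),$$
so some $\mu\in W_w$ restricts to a non-zero rational function on $Z$. This function has a zero above each point of $P$ which is carried. By Lemma \ref{lem_poles}(1) its number of zeros is at most
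$$(2w-1)\,e\deg B\leq e\big(4s(w-1)+2s\big)\leq e\big(4(g+r)+2g\big).\qedhere$$
\end{proof}

\begin{example}\label{ex_hyperelliptic}
Let $C$ be given by $y^2=(z-t)f(z)$, where $f\in\C[z]$ is squarefree of degree $2g+1$, and consider the movement of degree one with $Dz=0$. Its branching divisor is the point $z=t$, and it carries the other $2g+1$ Weierstrass points. Here $r=0$, $s=1$ and $w=g+1$, so the bound $(2w-1)e\deg B$ in the last proof is attained.

Adding $r$ pairs of conjugate points to the Weierstrass points of this curve, we get $2g+2r+2$ points whose differences generate a group of rank at most $r$. So no bound of smaller order than $g+r$ is possible in Theorem \ref{thm_intro2}.
\end{example}

\subsection{Leading terms of Manin functions}
We will produce movements as components of the zero set of two Manin functions and their derivatives. To see that this set has the right dimension we look at the terms of top weight.

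Let $\omega=a\,dz$ and put $\zeta(\varepsilon)=\sum_{j\geq1}z_j\varepsilon^j/j!$. Define $\tau_j(\omega)\in F[z_1,\dots,z_j]$ by
\begin{equation}\label{eq_tau}
\sum_{j\geq1}\tau_j(\omega)\frac{\varepsilon^j}{j!}=\sum_{n\geq1}\partial_z^{n-1}a\,\frac{\zeta(\varepsilon)^n}{n!}.
\end{equation}
The terms of weight $w$ in $D^w\phi$ are those in which $\partial_t$ is never applied. So by \eqref{eq_local} and the chain rule, the part of weight $w$ of a function in $\Man_w$ with symbol $\omega$ is $\tau_w(\omega)$.

\begin{lemma}\label{lem_leading}
Let $\omega_1,\omega_2\in H^0(C,\Omega)$ be linearly independent and let $m\geq1$. Over an algebraic closure of $F$, the only solution of
$$\tau_j(\omega_1)=\tau_j(\omega_2)=0,\qquad m+1\leq j\leq 2m,$$
is $z_1=\dots=z_{2m}=0$.
\end{lemma}
\begin{proof}
Write $\omega_i=a_i\,dz$. Let $E$ be the field of Puiseux series at some point of $C$. It is algebraically closed, contains $F$, carries the derivation $\partial_z$, and contains elements $\phi_i$ with $\partial_z\phi_i=a_i$. Take a solution $(z_1,\dots,z_{2m})$ in $E$. Since $\tau_j(\omega_1)-a_1z_j$ involves only $z_1,\dots,z_{j-1}$, we can choose $z_j\in E$ for $j>2m$ so that $\tau_j(\omega_1)=0$ for all $j>m$. We get a series $\zeta\in\varepsilon E[[\varepsilon]]$, and we have to show that $\zeta=0$.

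For $f\in E$ put $\widetilde f=\sum_{n\geq0}\partial_z^nf\,\zeta^n/n!$, and let $y_i=\widetilde\phi_i$. Let $\partial_z$ act on $E[[\varepsilon]]$ through the coefficients. Then
$$\partial_zy_i=\widetilde a_i\,(1+\partial_z\zeta),\qquad \partial_\varepsilon y_i=\widetilde a_i\,\partial_\varepsilon\zeta.$$
So if $\{v,v'\}=\partial_zv\,\partial_\varepsilon v'-\partial_\varepsilon v\,\partial_zv'$, we have $\{y_1,y_2\}=0$.

By \eqref{eq_tau} the series $y_1$ is a polynomial of degree at most $m$, and $y_2=Q+G$ with $\deg Q\leq m$ and $G\in\varepsilon^{2m+1}E[[\varepsilon]]$. Hence $\{y_1,G\}=-\{y_1,Q\}$ is a polynomial of degree at most $2m-1$. If $G$ had a non-zero lowest term $c\,\varepsilon^n$, then $\{y_1,G\}$ would have lowest term $n\,c\,a_1\varepsilon^{n-1}$, with $n-1\geq2m$. Therefore $G=0$, and $y_2$ is a polynomial too.

Suppose $\zeta\neq0$. The homomorphism $f\mapsto\widetilde f$ defines a non-constant formal arc on the curve $C_E$, hence an embedding of $E(C)$ in $E((\varepsilon))$ over $E$. It sends the non-constant function $\omega_2/\omega_1$ to $\partial_\varepsilon y_2/\partial_\varepsilon y_1\in E(\varepsilon)$. So the field generated by $E(C)$ and $\varepsilon$ is the function field of a finite cover of $C_E$. On this cover the pullback of $\omega_1$ equals $dy_1$. But a non-zero regular differential on a smooth projective curve in characteristic zero is never exact.
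\end{proof}

\subsection{Intersections in the jet space}
Fix $N\geq1$, and let $R^N\subset R$ be the subalgebra generated over $\mathcal O_C$ by $z_1,\dots,z_N$. Its relative spectrum $J\to C$ is a smooth variety of dimension $N+1$, and each $x\in C(K)$ has a jet $(z_1[x],\dots,z_N[x])$ in the fiber of $J$ over $x$. Let $R^N_w$ be the part of $R^N$ of weight at most $w$. Following Green--Griffiths \cite{GG80} we use a weighted compactification
$$\overline J=\mathrm{Proj}_C\bigoplus_{w\geq0}R^N_w.$$
This is a projective variety, and a locally trivial bundle over $C$ with fiber $\mathbb P(1,1,2,\dots,N)$. The divisor $H=\overline J\setminus J$ is $\mathbb Q$-Cartier, and is ample on each fiber, with top self-intersection $1/N!$ there. We write $\lambda_N=1+\frac12+\dots+\frac1N$.

\begin{lemma}\label{lem_numbers}
In the above notation:
\begin{enumerate}
\item $H^{N+1}=(2g-2)\lambda_N/N!$.
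\item If $\Sigma$ is an irreducible $d$-dimensional subvariety of a fiber and $\Sigma\not\subseteq H$, then $H^d\cdot\Sigma\geq (N-d)!/N!$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq_change} the bundle $R^N_w$ has a filtration with one quotient $\Omega^{l_1+\dots+l_N}$ for each monomial $z_1^{l_1}\cdots z_N^{l_N}$ of weight at most $w$. The sum of $l_j$ over these monomials is asymptotic to $w^{N+1}/(j\,N!\,(N+1)!)$, and their number is $O(w^N)$. So for large and divisible $w$ we have
$$\chi(\overline J,wH)=\chi(C,R^N_w)\sim\frac{(2g-2)\lambda_N}{N!}\cdot\frac{w^{N+1}}{(N+1)!},$$
which gives (1).

For (2) choose $z_{j_1},\dots,z_{j_d}$ algebraically independent on $\Sigma\cap J$. Their monomials of weight at most $w$ are independent sections of $wH$ on $\Sigma$, and there are asymptotically $w^d/(d!\,j_1\cdots j_d)$ of them. As $H$ is ample on $\Sigma$, we get $H^d\cdot\Sigma\geq1/(j_1\cdots j_d)\geq(N-d)!/N!$.
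\end{proof}

For $m\geq1$ let us set
$$\Theta(g,r,m)=2g-2+\binom{2m}{m}\Big((2g-2)(2m+1)\lambda_{2m+1}+6g+4r\Big).$$

\begin{proposition}\label{prop_bezout}
If $m\geq1$ and $\dim V_{m+1}\geq2$, then $|P|\leq\Theta(g,r,m)$.
\end{proposition}
\begin{proof}
Choose $\mu_1,\mu_2\in W_{m+1}$ with independent symbols $\omega_1,\omega_2$, and let $P'$ be the set of points of $P$ where $\omega_1$ does not vanish. Thus $|P|\leq|P'|+2g-2$. Take $N=2m+1$, and denote by $f_1,\dots,f_{N+1}$ the functions
$$\mu_1,\ \mu_2,\ D\mu_1,\ D\mu_2,\ \dots,\ D^m\mu_1,\ D^m\mu_2$$
on $J$. Their weights $w_1,\dots,w_{N+1}$ are $m+1,m+1,\dots,N,N$. The divisors $\Delta_i=\mathrm{div}(f_i)+w_iH$ on $\overline J$ are effective, and contain the jets of all points of $P$.

By Lemma \ref{lem_leading}, on the generic fiber the leading terms of $f_1,\dots,f_{2m}$ vanish simultaneously only if $z_1=\dots=z_{2m}=0$, and then that of $f_N$ vanishes only if $z_N=0$. So on the generic fiber $\Delta_1\cap\dots\cap\Delta_N$ misses $H$, hence is finite. Since the $\Delta_i$ are ample there, all partial intersections have the expected dimension on the generic fiber. We can therefore define effective $\mathbb Q$-cycles by $Y_0=\overline J$ and
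$$\Delta_i\cdot Y_{i-1}=Y_i+\Sigma_i,\qquad i=1,\dots,N,$$
where the components of $Y_i$ dominate $C$ and those of $\Sigma_i$ lie in fibers. Components which meet $J$ have integer coefficients.

Write $Y_N=\sum_Z\nu_ZZ$, and let $e_Z$ be the degree of the curve $Z$ over $C$. No $Z$ lies in $H$, so $H\cdot Z\geq0$. The number $\nu_Z$ is the length of $F[z_1,\dots,z_N]/(f_1,\dots,f_N)$ at the generic point of $Z$. Intersecting on the generic fiber and on $\overline J$, and using Lemma \ref{lem_numbers}(1), we obtain
\begin{equation}\label{eq_degree}
\sum_Z\nu_Ze_Z=\frac{w_1\cdots w_N}{N!}=\binom{2m}{m},
\end{equation}
\begin{equation}\label{eq_height}
\begin{split}
\sum_{i=1}^Nw_{i+1}\cdots w_{N+1}\,H^{N+1-i}\cdot\Sigma_i+\sum_Z\nu_ZN\,H\cdot Z
&=w_1\cdots w_{N+1}\,H^{N+1}\\
&=\binom{2m}{m}(2g-2)N\lambda_N.
\end{split}
\end{equation}

The jet of each point of $P'$ lies on some $\Sigma_i$ or on some $Z$. A component of $\Sigma_i$ contains at most one such jet, because it lies in a fiber. If it contains one, it contributes at least $1$ to \eqref{eq_height}: this follows from Lemma \ref{lem_numbers}(2), since the product of the last $d$ weights is at least $N!/(N-d)!$. The other components contribute non-negatively. So, by \eqref{eq_degree} and \eqref{eq_height}, the proposition follows from the claim that the number $n_Z$ of points of $P'$ whose jet lies on $Z$ satisfies
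\begin{equation}\label{eq_claim}
n_Z\leq\nu_ZN\,H\cdot Z+\nu_Ze_Z(6g+4r).
\end{equation}

To prove the claim, write $\nu=\nu_Z$ and replace $Z$ by its normalization. For $l\geq0$ let $I_l\subseteq R_F$ be the ideal generated by all the $D^j\mu_1$ and by the $D^j\mu_2$ with $j<m+l$. Notice that $DI_l\subseteq I_{l+1}$. By \eqref{eq_solve} the equations $D^j\mu_1=0$ with $j>m$ eliminate the variables $z_{N+1},z_{N+2},\dots$, so that
$$R_F/I_0\cong F[z_1,\dots,z_N]/(f_1,\dots,f_N).$$
Thus $Z$ corresponds to a maximal ideal $\mathfrak p\supseteq I_0$ with $R_F/\mathfrak p=K(Z)$, and all the $z_j$ become rational functions on $Z$.

Suppose that $q\in Z$ maps to the jet of $x\in P'$, and let $z$ be a coordinate at $x$. The equations $D^j\mu_1=0$ hold both on $Z$ and at $x$, and $\omega_1(x)\neq0$. By \eqref{eq_solve} and induction, we conclude that
\begin{equation}\label{eq_carried}
\text{every $z_j$ is regular at $q$, with value $z_j[x]$.}
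\end{equation}
We now distinguish two cases.

Assume first that $I_\nu\subseteq\mathfrak p$. The lengths of $(R_F/I_l)_{\mathfrak p}$ for $l=0,\dots,\nu$ are non-increasing and lie between $1$ and $\nu$, so two consecutive ones agree. Hence some $(I_l)_{\mathfrak p}$ with $l<\nu$ is stable under $D$. In characteristic zero the radical of a $D$-stable ideal is $D$-stable, so $D\mathfrak p\subseteq\mathfrak p$. Therefore $Z$ is a movement, and it is special because $\mu_1\in\mathfrak p$. By \eqref{eq_carried} and Proposition \ref{prop_movement} we get $n_Z\leq e_Z(6g+4r)$.

Assume now that $I_\nu\not\subseteq\mathfrak p$. Then some $f=D^j\mu_2$ of weight at most $N+\nu-1$ is non-zero on $Z$. It has at least $n_Z$ zeros by \eqref{eq_carried}, and we count its poles. For $q\in Z$ choose a coordinate $z$ at its image in $C$, write $\omega_1=a_1dz$, and put
$$\alpha_q=\ord_qa_1,\qquad \kappa_q=\max\Big(0,\ \max_{1\leq j\leq N}\frac{-\ord_qz_j}{j}\Big).$$
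Then $\sum\alpha_q=e_Z(2g-2)$. Moreover $\kappa_q$ is the local intersection number with $H$, so $\sum\kappa_q=H\cdot Z$.

For $j>N$ the function $a_1z_j$ agrees on $Z$ with a polynomial of weight at most $j$ in $z_1,\dots,z_{j-1}$, with coefficients regular at $q$. Each monomial $\prod z_{j_k}$ in it satisfies $\sum(j_k-N)_+\leq j-N-1$, where $(\cdot)_+$ is the positive part. By induction every $z_j$ has a pole of order at most $j\kappa_q+(j-N)_+\alpha_q$ at $q$. So the pole of $f$ has order at most $(N+\nu-1)\kappa_q+(\nu-1)\alpha_q$, and
$$n_Z\leq(N+\nu-1)\,H\cdot Z+(\nu-1)e_Z(2g-2).$$
Since $N+\nu-1\leq\nu N$, the claim \eqref{eq_claim} holds in this case too.
\end{proof}

To simplify the bound, notice that $4^{-m}\binom{2m}{m}\lambda_{2m+1}$ is non-increasing in $m$. Indeed this amounts to $\frac1{2m+2}+\frac1{2m+3}\leq\frac{\lambda_{2m+1}}{2m+1}$, which is checked directly for $m=1$ and follows from $\lambda_{2m+1}\geq2$ for $m\geq2$. So $\binom{2m}{m}\lambda_{2m+1}\leq\frac{11}{3}4^{m-1}$. Together with $\binom{2m}{m}\leq2\cdot4^{m-1}$ and $2m+1\leq3m$ this gives
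\begin{equation}\label{eq_simple}
\Theta(g,r,m)\leq4^{m-1}\big(22m(g-1)+14g+8r\big).
\end{equation}

We can now prove the main result.

\begin{theorem}\label{thm_main}
Let $P\subset C(K)$ be a finite set of non-constant points of differential rank at most $r$, and let $m=1+\lfloor r/(g-1)\rfloor$. Then
$$|P|\leq\Theta(g,r,m)\leq36\,(g+r)\,4^{\lfloor r/(g-1)\rfloor}.$$
\end{theorem}
\begin{proof}
The second inequality follows from \eqref{eq_simple} and $m(g-1)\leq g+r$.

Suppose that $V_1\neq0$, and let $\mu=az_1+h\in W_1$ have symbol $\omega=a\,dz\neq0$. The derivation of $F$ which extends $\partial$ and sends $z$ to $-h/a$ is a movement of degree one on which $\mu$ restricts to zero. Applying \eqref{eq_solve} to the functions $D^j\mu$, we see that it carries every point of $P$ at which $\omega$ does not vanish. By Proposition \ref{prop_movement} we get $|P|\leq2g-2+6g+4r\leq\Theta(g,r,m)$.

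Suppose that $V_1=0$. If $\dim V_{m+1}\leq1$, then \eqref{eq_count} with $w=m+1$ gives $m\geq mg-r$, contrary to the choice of $m$. So $\dim V_{m+1}\geq2$ and Proposition \ref{prop_bezout} applies.
\end{proof}

\subsection{Families of curves}
Let us translate Theorem \ref{thm_main} into geometric terms. We denote by $M_{g,1}$ the coarse moduli space of pointed curves.

\begin{corollary}\label{cor_families}
Let $\mathcal C\to S$ be a smooth projective family of curves of genus $g\geq2$ over an irreducible complex variety. Let $x_1,\dots,x_n$ be distinct sections, each inducing a non-constant map $S\to M_{g,1}$. If the classes of the $x_i-x_1$ generate a group of rank at most $r$, then $n\leq\Theta(g,r,1+\lfloor r/(g-1)\rfloor)$. In particular Theorem \ref{thm_intro2} and part (1) of Theorem \ref{thm_intro1} hold.
\end{corollary}
\begin{proof}
Choose an irreducible curve in $S$ through a general point, with a general tangent direction. Over it the sections remain distinct, the maps to $M_{g,1}$ remain non-constant, and the rank does not increase. The algebraic closure of its function field is isomorphic to $K$, and we apply Theorem \ref{thm_main}.

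Now let $C$ and $\Gamma$ be as in Theorem \ref{thm_intro2}, and take finitely many points of $\iota^{-1}(\Gamma)$. The curve and the points are defined over a finitely generated $\Qbar$-subalgebra of $\C$. After localizing, this gives a smooth family with sections over an irreducible $\Qbar$-variety, and the differences of the sections generate a group of rank at most $r$. The moduli map of the family is non-constant, because $C$ cannot be defined over $\Qbar$. Extending scalars to $\C$ we are in the above situation. Part (1) of Theorem \ref{thm_intro1} is the case $r=0$.
\end{proof}

\begin{corollary}\label{cor_sections}
Let $S$ be a smooth connected complex algebraic curve with Euler characteristic $-k<0$. A non-isotrivial smooth projective family of curves of genus $g\geq2$ over $S$ has at most $36(2k+1)256^k\,g$ sections.
\end{corollary}
\begin{proof}
By the Ogg--Shafarevich bound (see \cite{OG62}), the group of sections of the relative Jacobian, modulo the complex points of its constant part, has rank at most $2gk$. By Lemma \ref{lem_abel} any finite set of sections has differential rank at most $2gk$. Apply Theorem \ref{thm_main}, and notice that $2gk/(g-1)\leq4k$.
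\end{proof}

For a constant curve we get a bound in the theorem of de Franchis which is simply exponential in the genus $g'$ of the source, uniformly in the target. It may be compared with the bounds of the form $(cg')^{2g'}$ in \cite{TA99,NP07}.

\begin{corollary}\label{cor_defranchis}
Let $X'$ and $X$ be compact Riemann surfaces of genera $g'\geq g\geq2$. There are at most $10gg'4^{g'}$ non-constant holomorphic maps $X'\to X$.
\end{corollary}
\begin{proof}
Choose a non-constant function $t$ on $X'$, so that $\C(X')\subset K$. Let $C=X_K$, and take $\eta_i=a_idz$ defined over $\C$. The only derivation of $\mathcal O_C$ extending $\partial$ is the one which is trivial on $\C(X)$. So a finite set of non-constant maps is a set $P$ of non-constant points.

By \eqref{eq_explicit} each $\theta_i=a_iz_1$ is a Manin function, with $\theta_i[f]=f^*\eta_i/dt$. Looking at symbols, we see that $1$ and the $D^j\theta_i$ span all Manin functions. So evaluation at $f$ depends affinely over $\C$ on the linear map $f^*:H^0(X,\Omega)\to H^0(X',\Omega)$, and $P$ has differential rank at most $gg'$. Let $L\in K[\partial]$ be the monic operator of order $g'$ which kills $\alpha/dt$ for all $\alpha\in H^0(X',\Omega)$. Then $L(D)\theta_i\in W_{g'+1}$ has symbol $\eta_i$. Proposition \ref{prop_bezout} and \eqref{eq_simple} give
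$$|P|\leq\Theta(g,gg',g')\leq4^{g'-1}(30gg'+14g)\leq10gg'4^{g'}.\qedhere$$
\end{proof}

\section{Curves over number fields}\label{sec_algebraic}

A torsion packet on a curve defined over $\Qbar$ may admit no deformation at all, and then the previous section says nothing about it. However, infinitely many packets of the same size fit into a family. We show that the family can be chosen so that its sections generate a group of rank at most $2g$, a range in which Theorem \ref{thm_main} is still linear in $g$.

\subsection{Dense sets of torsion points}
Let $\mathcal A\to S$ be an abelian scheme of relative dimension $d\geq1$ over a smooth irreducible complex quasi-projective variety, and let $\sigma$ be a section. Over a small ball $U\subset S$, write a logarithm of $\sigma$ as a real combination of a basis of periods. The coefficients define the \emph{Betti map} $\beta:U\to\mathbb R^{2d}$. It is real analytic, and $\sigma(s)$ is torsion exactly when $\beta(s)$ is rational. We need the following criterion of Gao--Habegger, which we state for sections only.

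\begin{theorem}[{\cite[Theorem 1.3]{GH23}}]\label{thm_gh}
Assume that the union of the multiples of $\sigma$ is Zariski dense in $\mathcal A$, and that $\sigma(s)$ is torsion for a Zariski dense set of points $s\in S$. Then the Betti map is a submersion at some point.
\end{theorem}

\begin{lemma}\label{lem_smaller}
Under the hypotheses of Theorem \ref{thm_gh}, let $\mathcal A\to\mathcal A'$ be a surjective homomorphism to an abelian scheme of relative dimension $d'$, with $0<d'<d$. Then there is an irreducible subvariety $S'\subset S$ with $0<\dim S'<\dim S$, such that $\sigma(s)$ is torsion for a Zariski dense set of points $s\in S'$.
\end{lemma}
\begin{proof}
Choose a ball $U$ on which $\beta$ is a submersion. In particular $\dim S\geq d$, and there is $s_0\in U$ such that $\beta(s_0)$ is rational. The Betti map of the image $\sigma'$ of $\sigma$ in $\mathcal A'$ is $\beta'=\Pi\circ\beta$, where $\Pi:\mathbb R^{2d}\to\mathbb R^{2d'}$ is a surjective linear map defined over $\mathbb Q$.

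Let $k$ be the order of $\sigma'(s_0)$. Near $s_0$ the algebraic set $\{k\sigma'=0\}$ coincides with the fiber of $\beta'$ through $s_0$. So near $s_0$ it has pure complex dimension $\dim S-d'$, which is positive. The restriction of $\beta$ to this fiber is an open map to a rational affine subspace of $\mathbb R^{2d}$, hence the points where $\beta$ is rational are dense in the fiber. Any irreducible component $S'$ of $\{k\sigma'=0\}$ through $s_0$ has the required properties.
\end{proof}

\subsection{Finiteness of large torsion packets}
The next statement contains part (2) of Theorem \ref{thm_intro1}.

\begin{theorem}\label{thm_exceptions}
Let $g\geq2$ and $n>\Theta(g,2g,1+\lfloor2g/(g-1)\rfloor)$. Up to isomorphism there are only finitely many complex curves of genus $g$ with $n$ distinct marked points in one torsion packet. For $g\geq4$ this holds as soon as $n>1008g$.
\end{theorem}
\begin{proof}
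Let $\mathcal M$ be the fine moduli space of curves of genus $g$ with level $3$ structure and $n$ distinct marked points $x_1,\dots,x_n$. Let $\mathcal T\subset\mathcal M$ be the set where all the $x_i-x_1$ are torsion, and suppose that it is infinite. Then there are irreducible subvarieties of $\mathcal M$ of positive dimension in which the points of $\mathcal T$ are Zariski dense. Let $S_0$ be one of minimal dimension.

Let $C$ be the curve over the geometric generic point of $S_0$. Let $A$ be the identity component of the Zariski closure of the group generated by
$$(x_2-x_1,\dots,x_n-x_1)\in\Jac(C)^{n-1}.$$
Some positive multiple $\sigma$ of this point lies in $A$, and the multiples of $\sigma$ are Zariski dense in $A$.

We claim that $A$ is zero or simple. Otherwise it has a quotient $A'$ with $0<\dim A'<\dim A$. The data $A$, $A'$ and $\sigma$ spread out over a smooth irreducible affine variety $S$ with an \'etale map to $S_0$, and satisfy the hypotheses of Lemma \ref{lem_smaller}. The closure of the image of $S'$ in $\mathcal M$ then contradicts the minimality of $S_0$.

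If $A$ is simple of dimension $d$, the division algebra $\mathrm{End}(A)\otimes\mathbb Q$ acts on the first rational homology of $A$ (for any complex embedding of a field of definition), so it has dimension at most $2d$. Moreover $A$ occurs at most $g/d$ times as an isogeny factor of $\Jac(C)$. So in all cases $\Hom(A,\Jac(C))$ has rank at most $2g$. A multiple of each $x_i-x_1$ is the image of $\sigma$ under such a homomorphism. Hence these differences generate a group of rank at most $2g$.

It remains to check that each $x_i$ induces a non-constant map $S_0\to M_{g,1}$. This is clear if the curve varies along $S_0$. If it does not, then $S_0\subset X^n$ for a fixed curve $X$, and some coordinate $x_j$ is non-constant. If another coordinate $x_i$ were constant, its torsion packet would contain the infinite set $x_j(\mathcal T\cap S_0)$, contrary to Raynaud's theorem. As $X$ has finitely many automorphisms, all the maps to $M_{g,1}$ are non-constant.

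Corollary \ref{cor_families} with $r=2g$ now contradicts the choice of $n$. Finally, for $g\geq4$ we have $\lfloor2g/(g-1)\rfloor=2$, and since $\lambda_7=363/140$ we get
$$\Theta(g,2g,3)\leq2g+20\,(14\lambda_7\,g+14g)=1008g.\qedhere$$
\end{proof}

The above results leave the following questions open.

\begin{question}
Does a linear bound hold for the torsion packets of all complex curves, with no exceptions?
\end{question}

\begin{question}
Is the largest size of a torsion packet on a non-isotrivial curve of genus $g$ in characteristic zero asymptotic to $2g$?
\end{question}

\end{document}
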